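\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{booktabs}
\usepackage[shortlabels]{enumitem}
    \setenumerate[0]{label={\rm (\roman*)}, leftmargin=*, itemsep=.5ex}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oL}{\overline{L}}
\newcommand{\oH}{\overline{H}}
\newcommand{\step}[1]{\medskip\noindent\underline{\emph{#1}}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
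\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\spe}{sp}

\title[Noether's problem for connected Chevalley groups]{A negative answer to Noether's problem for connected Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Noether's problem, retract rationality, Chevalley groups, Frobenius algebras, Brauer group, logarithmic differential forms}
\subjclass[2020]{14E08, 20G15, 13A50, 17A36, 16K50}


\begin{document}

\begin{abstract}
    We construct connected semisimple groups over $\C$ for which the field of invariants of a generically free representation is not stably rational, and not even retract rational.
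    For every irreducible root system $\Phi$ other than $G_2$, $F_4$ and $E_8$, there is such a group all of whose simple factors have type $\Phi$.
    Each of these groups is the automorphism group of a commutative Frobenius algebra with a twisted form that cannot be obtained from any construction with free parameters.
\end{abstract}

\maketitle

\section*{Introduction}

In 1919, Leonard E. Dickson obtained the octonions by a doubling process.
Over a field of characteristic not $2$, this process produces every octonion algebra, and hence every group of type $G_2$, out of three freely chosen scalars.
Half a century later, Jacques Tits found two constructions that produce every Albert algebra, and hence every group of type $F_4$; see~\cite[\S\S 33, 39]{KMRT98}.
In 2020, Tom De Medts and Michiel Van Couwenberghe attached explicit commutative Frobenius algebras to the simple Chevalley groups of simply laced type~\cite{DMVC21}, and Maurice Chayet and Skip Garibaldi independently found closely related algebras for all types~\cite{CG21}.
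One would like every Chevalley group $G$ to have an algebra that does for $G$ what the octonions do for $G_2$: all of its twisted forms should come from a recipe with free parameters.

Whether such a recipe exists depends only on the automorphism group $G$.
By work of David J. Saltman and Alexander Merkurjev~\cite{Sal84a,Mer17}, it amounts to the \emph{retract rationality} of the field of invariants $\C(W)^G$ of a generically free representation $W$.
The question whether this field is rational, stably rational or retract rational is known as \emph{Noether's problem}.
For finite groups, Saltman gave a negative answer in 1984, using the unramified Brauer group~\cite{Sal84b}.
For connected groups, Fedor Bogomolov showed that this obstruction always vanishes~\cite{Bog87}.
The next obstruction, unramified cohomology of degree $3$, vanishes over $\C$ for simply connected groups~\cite{Mer02,Gar06} and for reductive groups of type $A$~\cite{Mer18}.
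Merkurjev conjectured that spin groups of large rank are counterexamples~\cite{Mer17}.
As far as we know, however, no connected counterexample over an algebraically closed field has been found.
We refer to~\cite{CTS07,Mer17} for surveys.

We show that Noether's problem has a negative answer for connected groups, so that the wish above cannot be fulfilled in general.
Our groups are semisimple with many simple factors; the easiest one is a central quotient of a power of $\SL_2$.
We do not settle the problem for simple groups such as $\PGL_n$, $\Spin_n$ or $E_8$.

A torsor under one of our groups gives a family of Brauer classes of bounded index that satisfy prescribed linear relations.
Along a valuation of residue characteristic $p$, these classes reduce to differential $2$-forms of bounded rank.
We choose the relations so that the $2$-forms remember a point on a product of curves of positive genus.
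Such a point cannot move in a rational family, and this prevents the torsor from being deformed into the trivial one.

Several ingredients have a history.
The reduction of symbols to differential forms is taken from the work of Bloch and Kato~\cite{BK86}, and Bloch and Esnault used it to detect unramified classes~\cite{BE96}.
Differential forms in characteristic $p$ were brought into rationality questions by Koll\'ar~\cite{Kol95}, and following a rational curve through a chain of reductions is the usual way to specialize $R$-equivalence~\cite{Kol04}.
Our linear algebra is a variant of theorems of Chow and Westwick on Grassmannians~\cite{Cho49,Wes64}.
Finally, the recovery of field operations from Steinberg relations is in the spirit of von Staudt's constructions and of the work of Bogomolov and Tschinkel~\cite{BT09}.

\subsection*{Organization of the paper.}

Section~\ref{sec:param} translates Noether's problem into a question about families of torsors over the projective line.
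In Section~\ref{sec:forms}, we pass from Brauer classes to differential forms and we describe what happens to such a family.

The heart of the paper consists of Sections~\ref{sec:exterior} and~\ref{sec:rigid}.
We first show that a sufficiently non-degenerate system of $2$-forms of bounded rank comes from a system of $1$-forms.
We then write down a system that admits no rational deformation.

The groups are constructed in Section~\ref{sec:group}, first by a general procedure and then for each type.
A topological computation that is only needed for $E_6$ and $E_7$ can be found in Appendix~\ref{app:E}.

We return to Frobenius algebras in Section~\ref{sec:algebra}.
Theorems~\ref{thm:main} and~\ref{thm:algebra} together give the following result.

\begin{theorem*}
    Let $H$ be a simply connected simple Chevalley group, not of type $G_2$, $F_4$ or $E_8$.
    There exist an integer $N$ and a central subgroup $C$ of $H^N$ such that the connected semisimple group $G = H^N/C$ has the following properties.
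    \begin{enumerate}
        \item For every field $k$ of characteristic $0$ and every generically free representation $W$ of $G$ over $k$, the field $k(W)^G$ is not retract rational over $k$. In particular, $\C(W)^G$ is not stably rational.
        \item For every embedding $G \leq \SL_n$ over $\C$, the homogeneous space $\SL_n/G$ is not retract rational.
        \item Over $\C$, the group $G$ is the automorphism group of a commutative unital Frobenius algebra with a twisted form that does not occur in any construction with free parameters.
    \end{enumerate}
\end{theorem*}

\section{Parametrizing torsors}
\label{sec:param}

Unless stated otherwise, varieties and linear algebraic groups are defined over $\C$, and $L$ denotes a field containing $\C$.

\begin{definition}
    Let $G$ be a linear algebraic group.
    \begin{enumerate}
        \item A representation $W$ of $G$ is \emph{generically free} if some dense $G$-stable open subset of $W$ is a $G$-torsor over a variety $X$. In this case, $\C(X) = \C(W)^G$.
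        \item An irreducible variety, or its function field, is \emph{retract rational} if the identity map of some dense open subset factors through an open subset of an affine space. Rational and stably rational varieties are retract rational.
        \item A $G$-torsor $\xi$ over $L$ is \emph{$R$-trivial} if there is a $G$-torsor over an open subset of $\PP^1_L$ containing $0$ and $\infty$ whose fiber at $0$ is $\xi$ and whose fiber at $\infty$ is trivial.
    \end{enumerate}
\end{definition}

The following lemma is well known; see~\cite{Mer17}.

\begin{lemma}
    \label{lem:Rtrivial}
    Let $\xi$ be a $G$-torsor over $L$. Each of the following conditions implies that $\xi$ is $R$-trivial.
    \begin{enumerate}
        \item There is a $G$-torsor over an open subset $Y$ of a complex affine space whose fiber at some point $y \in Y(L)$ is $\xi$.
        \item The field $\C(W)^G$ is retract rational for some generically free representation $W$.
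        \item The variety $\SL_n/G$ is retract rational for some embedding $G \leq \SL_n$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    \begin{enumerate}
        \item The fiber at a point $y_0 \in Y(\C)$ is trivial. Pull the torsor back along $s \mapsto (y + sy_0)/(1+s)$.
        \item Let $U \subseteq W$ be a dense open subset which is a torsor over $X$. After shrinking $X$, the identity of $X$ factors as $X \to Y \to X$ with $Y$ as in (i).
            By Hilbert's Theorem~90, the twist of $W$ by $\xi$ is a vector space over $L$, so the twist of $U$ has an $L$-point.
            The fiber of $U \to X$ over the image of this point is $\xi$.
            Now apply (i) to the pullback of $U$ to $Y$.
        \item The twist of $\SL_n$ by $\xi$ is an $\SL_n$-torsor. It is therefore trivial, and its $L$-points are dense. We conclude as in (ii). \qedhere
    \end{enumerate}
\end{proof}

Our task is thus to find one torsor under a connected group that is not $R$-trivial.

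\section{From Brauer classes to differential forms}
\label{sec:forms}

We fix a prime $p$ and identify $\mu_p(\C)$ with $\Z/p$.
Let $k_*(L)$ be the Milnor $K$-ring of $L$ modulo $p$.
It is generated by $k_1(L) = L^\times/L^{\times p}$, subject to the Steinberg relations $\{a,1-a\} = 0$.
Since $-1$ is a $p$-th power in $L$, we have $\{a,a\} = \{a,-1\} = 0$.
By the Merkurjev--Suslin theorem~\cite{MS82}, we can identify
\[
    k_2(L) = H^2(L,\Z/p) = \Br(L)[p],
\]
where a \emph{symbol} $\{a,b\}$ corresponds to the class of a cyclic algebra of degree $p$.

We begin with some terminology from multilinear algebra.

\begin{definition}
    Let $E$ be a vector space over a field and let $\omega \in \Lambda^2 E$.
    We often write the product of the exterior algebra by juxtaposition.
    \begin{enumerate}
        \item The \emph{support} of $\omega$ is the smallest subspace $U$ with $\omega \in \Lambda^2 U$, and the \emph{rank} of $\omega$ is $\dim U$.
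            The rank does not change under field extensions.
            It is at most $2r$ if and only if $\omega$ is a sum of $r$ \emph{decomposable} elements $u \wedge w$.
        \item If $\omega = \sum_i \theta_i$ with all $\theta_i$ decomposable, then the \emph{divided powers} of $\omega$ are
            \[
                \gamma_j(\omega) \coloneqq \sum_{i_1 < \dots < i_j} \theta_{i_1} \cdots \theta_{i_j} \in \Lambda^{2j} E.
            \]
            Their coordinates are the Pfaffians of the principal submatrices of $\omega$, so they only depend on $\omega$.
            We have $\gamma_j(\omega+\omega') = \sum_i \gamma_i(\omega)\gamma_{j-i}(\omega')$, and $\gamma_{r+1}(\omega) = 0$ if and only if $\omega$ has rank at most $2r$.
    \end{enumerate}
\end{definition}

\begin{definition}
    \label{def:forms}
    Let $F$ be a field of characteristic $p$ and let $\Omega^*_F$ be its algebra of absolute differential forms.
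    \begin{enumerate}
        \item We write $\dlog a \coloneqq da/a$. A $2$-form is \emph{logarithmic} if it is a sum of forms $\dlog a \wedge \dlog b$.
            Logarithmic forms are closed and they are fixed by the Cartier operator $\mathcal{C}$.
            Recall that $\mathcal{C}(a^p\omega) = a\,\mathcal{C}(\omega)$ for closed forms $\omega$, and that $da = 0$ if and only if $a \in F^p$; see~\cite[Chapter~9]{GS06}.
        \item Let $\sigma$ be a variable and let $\mathcal{O}$ be the localization of $F[\sigma]$ at $(\sigma)$.
            Setting $\sigma = 0$ and $\dlog\sigma = 0$ defines a homomorphism of $F$-algebras
            \[
                \spe_0 \colon (\mathcal{O} \otimes_F \Omega^*_F) \oplus \dlog\sigma \wedge (\mathcal{O} \otimes_F \Omega^*_F) \to \Omega^*_F .
            \]
            Its domain is a subalgebra of $\Omega^*_{F(\sigma)}$ containing $\dlog f$ for every $f \in F(\sigma)^\times$.
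            We have $\spe_0(\dlog f) = \dlog f_0$, where $f_0$ is the first non-zero coefficient of the Laurent expansion of $f$ at $0$.
            Replacing $\sigma$ by $\sigma^{-1}$, we obtain $\spe_\infty$.
            Both maps restrict to the identity on $\Omega^*_F$.
    \end{enumerate}
\end{definition}

Using an abstract isomorphism $\C \cong \overline{\Q}_p$, we fix a valuation $v$ on $\C$ with value group $\Q$ and residue field $\overline{\F}_p$.

\begin{definition}
    By a \emph{valued field}, we mean a field $L \supseteq \C$ with an extension of $v$ whose value group is still $\Q$.
    We denote its residue field by $\oL$.
    For $a \in L^\times$, choose $c \in \C^\times$ with $v(c) = v(a)$ and let
    \[
        \rho(a) \coloneqq \dlog \overline{a/c} \in \Omega^1_{\oL}.
    \]
    Since $d$ vanishes on $\overline{\F}_p$, this does not depend on $c$.
\end{definition}

\begin{lemma}
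    \label{lem:rho}
    Let $L$ be a valued field.
    \begin{enumerate}
        \item The map $\rho$ extends to a ring homomorphism $\rho \colon k_*(L) \to \Omega^*_{\oL}$, compatible with extensions of valued fields.
        \item If $b \in k_2(L)$ has index dividing $p^r$, then $\rho(b)$ has rank at most $2r$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    \begin{enumerate}
        \item The map $\rho$ is a homomorphism on $L^\times$ and kills $p$-th powers, so we only need $\rho(a) \wedge \rho(1-a) = 0$.
            If $a$ or $1-a$ has positive value, then one of the two factors vanishes.
            If $v(a) < 0$, then the two factors are equal.
            In the remaining case, both are multiples of $d\bar a$.
        \item Let $L'$ be a splitting field of $b$ of degree at most $p^r$ and extend the valuation to $L'$.
            Then $L'$ is a valued field and its residue field $F$ has degree at most $p^r$ over $\oL$.
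            Hence $F$ is reached from $\oL$ by a separable extension followed by at most $r$ extensions of the form $F_1 \subset F_2 = F_1(a^{1/p})$.
            The map $F_2 \otimes \Omega^1_{F_1} \to \Omega^1_{F_2}$ is bijective for a separable step, and its kernel is spanned by $da$ for the other steps.
            So the kernel $U$ of $F \otimes \Omega^1_{\oL} \to \Omega^1_F$ has dimension at most $r$.
            As $\rho(b)$ vanishes in $\Omega^2_F$, it lies in $U \wedge (F \otimes \Omega^1_{\oL})$, and its rank is at most $2r$. \qedhere
    \end{enumerate}
\end{proof}

Let $s$ be a variable.
There is a specialization map $s_0 \colon k_2(L(s)) \to k_2(L)$ with $s_0\{f,g\} = \{f_0,g_0\}$, where $f_0$ and $g_0$ are the first non-zero Laurent coefficients at $s = 0$; see~\cite[\S 7.1]{GS06}.
It factors through $k_2(L(\!(s)\!))$ and is the identity on $k_2(L)$.
Replacing $s$ by $s^{-1}$, we obtain $s_\infty$.
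We now show that a rational family of Brauer classes reduces to a chain of rational families of forms.

\begin{proposition}
    \label{prop:chain}
    Let $L$ be a valued field and let $B$ be a finite subset of $k_2(L(s))$.
    There are valuations $v_1,\dots,v_\ell$, each making $L(s)$ a valued field with residue field $\oL(\sigma)$, such that the corresponding maps $\rho_1,\dots,\rho_\ell$ satisfy
    \[
        \spe_0 \rho_1(b) = \rho\, s_0(b), \qquad
        \spe_\infty \rho_j(b) = \spe_0 \rho_{j+1}(b), \qquad
        \spe_\infty \rho_\ell(b) = \rho\, s_\infty(b)
    \]
    for all $b \in B$ and $1 \leq j < \ell$.
\end{proposition}
\begin{proof}
    For $t \in \Q$, consider the Gauss valuation
    \[
        v^t\Bigl(\sum_i a_i s^i\Bigr) \coloneqq \min_i \bigl(v(a_i) + it\bigr)
    \]
    and the corresponding map $\rho^t$.
    Its residue field is $\oL(\sigma)$, where $\sigma$ is the residue of $s/c$ for some $c \in \C^\times$ with $v(c) = t$.
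    For a non-zero polynomial $P = \sum_i a_i s^i$, let $i^-(t)$ and $i^+(t)$ be the smallest and the largest index at which the minimum is attained.
    These indices give the lowest and the highest term of the reduction of $P$, so
    \begin{equation}\label{eq:newton}
        \spe_0 \rho^t(P) = \rho(a_{i^-(t)}) \quad \text{and} \quad \spe_\infty \rho^t(P) = \rho(a_{i^+(t)}).
    \end{equation}
    There are only finitely many $t$ with $i^-(t) \neq i^+(t)$; call them the \emph{breaks} of $P$.
    Away from the breaks, the minimizing index is locally constant.
    It is the order of $P$ at $0$ for $t \gg 0$ and the degree of $P$ for $t \ll 0$.
    When $t$ decreases through a break, it jumps from $i^-(t)$ to $i^+(t)$.

    Write the elements of $B$ as sums of symbols whose entries are polynomials.
    Choose rational numbers $t_1 > \dots > t_\ell$, with $\ell \geq 1$, that include all breaks of these finitely many polynomials.
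    For each of these polynomials, $i^-(t_1)$ is its order at $0$, $i^+(t_j) = i^-(t_{j+1})$, and $i^+(t_\ell)$ is its degree.
    By~\eqref{eq:newton} and multiplicativity, the valuations $v_j \coloneqq v^{t_j}$ have the required properties.
\end{proof}

\section{Recovering a map from its exterior square}
\label{sec:exterior}

A Brauer class does not remember the entries $a$ and $b$ of a symbol $\{a,b\}$.
In this section, we show that a large enough system of $2$-forms does remember the corresponding $1$-forms, up to a common scalar.
We fix an integer $r \geq 1$ and put
\[
    m \coloneqq 8r^2 .
\]
The case $r = 1$ suffices for the groups built from $\SL_p$, $E_6$ or $E_7$.

\begin{lemma}
    \label{lem:ext}
    Let $E$ be a vector space and let $U$ be a subspace.
    \begin{enumerate}
        \item If $\theta \in \Lambda^j E$ is annihilated by more than $j$ linearly independent vectors, then $\theta = 0$.
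        \item If $0 \neq \eta \in \Lambda^j U$ and $\eta\theta = 0$, then $\theta$ lies in the ideal of $\Lambda^* E$ generated by $U$.
        \item If $\omega \in \Lambda^2 U$ has rank at least $4$ and $\theta \in \Lambda^2 E$ satisfies $\omega\theta \in \Lambda^4 U$, then $\theta \in \Lambda^2 U$.
        \item Let $\omega_0,\dots,\omega_r \in \Lambda^2 E$. If $\sum_{j \in J} \omega_j$ has rank at most $2r$ for every $J \subseteq \{0,\dots,r\}$, then $\omega_0 \cdots \omega_r = 0$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Choose a complement $U'$ of $U$, so that $\Lambda^* E = \Lambda^* U \otimes \Lambda^* U'$.
    \begin{enumerate}
        \item An element annihilated by independent vectors is divisible by their product.
        \item Let $\theta'$ be the component of $\theta$ in $1 \otimes \Lambda^* U'$. The component of $\eta\theta$ in $\Lambda^j U \otimes \Lambda^* U'$ is $\eta \otimes \theta'$, so $\theta' = 0$.
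        \item As $\omega$ is not divisible by a vector, multiplication by $\omega$ is injective on $\Lambda^0 U$ and on $\Lambda^1 U$. Hence the components of $\theta$ in $\Lambda^2 U'$ and in $U \otimes U'$ vanish.
        \item The addition formula for divided powers and inclusion--exclusion give
            \[
                \omega_0 \cdots \omega_r = \sum_J (-1)^{r+1-|J|}\, \gamma_{r+1}\Bigl(\sum_{j \in J} \omega_j\Bigr) = 0. \qedhere
            \]
    \end{enumerate}
\end{proof}

\begin{proposition}
    \label{prop:chow}
    Let $V$ be a vector space over $\F_p$, let $E$ be a vector space over a field $F$ of characteristic $p$, and let
    $\langle \cdot,\cdot \rangle \colon V \times V \to \Lambda^2 E$
    be an alternating $\F_p$-bilinear map. Call its values \emph{brackets}. Assume that
    \begin{enumerate}[label={\rm (\alph*)}]
        \item every sum of $r$ brackets has rank at most $2r$;
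        \item there are $e_1,\dots,e_m \in V$ with $\langle e_1,e_2 \rangle \langle e_3,e_4 \rangle \cdots \langle e_{m-1},e_m \rangle \neq 0$.
    \end{enumerate}
    Then there exist an additive map $g \colon V \to E$ and a scalar $c \in F^\times$ such that
    \[
        \langle u,u' \rangle = c\, g(u) \wedge g(u') \quad \text{for all } u,u' \in V.
    \]
    Moreover, $g(e_1),\dots,g(e_m)$ are linearly independent.
\end{proposition}
\begin{proof}
    We write $\omega_{ij} \coloneqq \langle e_i,e_j \rangle$ and proceed in four steps.

    \step{Claim 1: a product of brackets is alternating in all of its arguments.}
    It suffices to show that $\eta \coloneqq \langle u,u' \rangle \langle u,u'' \rangle$ vanishes for all $u,u',u'' \in V$.
    The sum of these two brackets is again a bracket.
    By (a) and Lemma~\ref{lem:ext}(iv), the element $\eta$ therefore annihilates every product of $r-1$ brackets.
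    For $r = 1$, this says that $\eta = 0$.
    Let $r > 1$ and suppose that $\eta \neq 0$.
    By (a), we have $\eta \in \Lambda^4 U$ for a subspace $U$ of dimension at most $4r$.
    By Lemma~\ref{lem:ext}(ii), every product of $r-1$ brackets lies in the ideal generated by $U$.
    Hence every product of $(r-1)(4r+1)$ brackets vanishes.
    This contradicts (b), because $(r-1)(4r+1) \leq m/2$.

    In particular, (b) remains true if we permute the $e_i$.

    \step{Claim 2: $\omega_{ij}$ has rank $2$ for $i \neq j$.}
    By symmetry, it is enough to consider $\omega_{12}$, which is non-zero by (b).
    Suppose that its support $U$ has dimension at least $4$.
    By Claim~1, we have
    \[
        \omega_{12}\omega_{1j} = \omega_{12}\omega_{2k} = 0 \quad \text{and} \quad \omega_{12}\omega_{jk} = -\omega_{1j}\omega_{2k}.
    \]
    Lemma~\ref{lem:ext}(iii) shows first that $\omega_{1j},\omega_{2k} \in \Lambda^2 U$ and then that $\omega_{jk} \in \Lambda^2 U$, for all $j$ and $k$.
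    Since $\dim U \leq 2r < m$, this contradicts (b).

    \step{Claim 3: $\omega_{ij} = c\, w_i w_j$ for some $c \in F^\times$ and independent $w_1,\dots,w_m \in E$.}
    Let $P_{ij}$ be the support of $\omega_{ij}$.
    Two of these planes meet non-trivially if they share an index, by Claim~1.
    Planes with pairwise disjoint sets of indices form a direct sum, by (b).
    In particular, $P_{13}$ meets $P_{34}$ while $P_{12}$ does not, so $P_{12} \neq P_{13}$.
    By symmetry, $P_{ij} \cap P_{ik}$ is a line for distinct $i,j,k$.
    Next, $P_{13}$ meets both $P_{12}$ and $P_{34}$, so $P_{13} \subseteq P_{12} \oplus P_{34}$.
    Likewise $P_{15} \subseteq P_{12} \oplus P_{56}$, and therefore $P_{13} \cap P_{15} \subseteq P_{12}$.
    By symmetry, the line $P_{ij} \cap P_{ik}$ lies in $P_{il}$ for every $l \neq i$.
    It thus only depends on $i$; let $w_i$ span it.

    We have $w_1 \in P_{13}$ and $w_2 \in P_{24}$, so $w_1$ and $w_2$ are independent and span $P_{12}$.
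    By symmetry, $\omega_{ij} = c_{ij} w_i w_j$ with $c_{ij} = c_{ji} \in F^\times$, and the $w_i$ are independent by (b).
    The relation $\omega_{ij}\omega_{kl} = -\omega_{ik}\omega_{jl}$ gives $c_{ij}c_{kl} = c_{ik}c_{jl}$ for distinct $i,j,k,l$.
    Rescale $w_2,\dots,w_m$ so that all $c_{1j}$ are $1$.
    Then all $c_{kl}$ with $k,l \geq 2$ have the same value $c$.
    Rescaling $w_1$, we obtain $c_{1j} = c$ as well.

    \step{Claim 4: the map $g$ exists, and $g(e_i) = w_i$.}
    Let $u \in V$.
    By Claim~1, the element $\langle u,e_i \rangle w_i \in \Lambda^3 E$ is annihilated by every $w_j$, so it vanishes by Lemma~\ref{lem:ext}(i).
    Hence $\langle u,e_i \rangle = c\, h_i w_i$ for some $h_i \in E$.
    The relation $\langle u,e_i \rangle \omega_{jk} = -\langle u,e_j \rangle \omega_{ik}$ now reads $(h_i - h_j) w_i w_j w_k = 0$.
    As this holds for all $k$, the vector $h_i - h_j$ lies in the span of $w_i$ and $w_j$.

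    Extend $w_1,\dots,w_m$ to a basis of $E$.
    For each basis vector $w$, the $w$-coordinate of $h_i$ is then the same for all $i$ with $w_i \neq w$.
    Let $g(u)$ be the vector with these coordinates. Then
    \[
        \langle u,e_i \rangle = c\, g(u) w_i \quad \text{for all } i.
    \]
    These equations determine $g(u)$ uniquely, so $g$ is additive and $g(e_i) = w_i$.
    Finally, the relation $\langle u,u' \rangle \omega_{ij} = -\langle u,e_i \rangle \langle u',e_j \rangle$ shows that
    \[
        \bigl( \langle u,u' \rangle - c\, g(u) g(u') \bigr) w_i w_j = 0
    \]
    for all $i$ and $j$. Two applications of Lemma~\ref{lem:ext}(i) finish the proof.
\end{proof}

\section{A rigid system of symbols}
\label{sec:rigid}

We keep $p$, $r$ and $m$ as before.
We will now encode a product of $m$ Fermat curves in finitely many Steinberg relations.

\begin{definition}
    \label{def:system}
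    Let $n \coloneqq 3$ if $p \neq 3$ and $n \coloneqq 4$ if $p = 3$.
    \begin{enumerate}
        \item Let $x_1,\dots,x_m$ be independent variables, indexed modulo $m$, and let
            \[
                K \coloneqq \C(x_1,\dots,x_m)(y_1,\dots,y_m), \quad \text{where } x_i^n + y_i^n = 1.
            \]
            Give $\C(x_1,\dots,x_m)$ the Gauss valuation with $v(x_i) = 0$ and extend it to $K$.
            Then $K$ is a valued field.
            By Kummer theory, the $\bar y_i$ generate a separable extension of $\overline{\F}_p(\bar x_1,\dots,\bar x_m)$ of degree $n^m$, which must be the full residue field $\kappa$ of $K$.
            Hence the $\rho(x_i)$ form a basis of $\Omega^1_\kappa$, and $\rho(y_i)$ is a non-zero multiple of $\rho(x_i)$.
        \item The \emph{marked pairs} are the pairs
            \[
                (u,\, u^j x_{i+1}) \ \text{ for } 0 \leq j < n \qquad \text{and} \qquad (u^n,\, x_{i+1}),
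            \]
            where $1 \leq i \leq m$ and $u \in \{x_i,y_i\}$.
            For each marked pair $(a,b)$, the forms $\rho(a)$ and $\rho(b)$ are linearly independent.
        \item Let $S$ be the set of all elements $a$, $b$ and $ab$, and let $S'$ be the set of all elements $(1-a)/(1-ab)$, where $(a,b)$ runs over the marked pairs.
            Each $a \in S$ is a unit of the valuation ring with $d\bar a \neq 0$.
        \item Write $[a]$ for the class of $a$ in $k_1(K)$.
            Let $V$ be the finite subgroup of $k_1(K)$ generated by the classes $[a]$ and $[1-a]$ for $a \in S$.
            Because
            \begin{equation}\label{eq:fiveterm}
                1 - \frac{1-a}{1-ab} = \frac{a(1-b)}{1-ab},
            \end{equation}
            it also contains $[e]$ and $[1-e]$ for $e \in S'$. We let
            \[
                D \coloneqq \Lambda^2 V \big/ \operatorname{span}\bigl\{ [a] \wedge [1-a] \bigm| a \in S \cup S' \bigr\}.
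            \]
        \item The product of $k_*(K)$ induces a linear map $\beta^\circ \colon D \to k_2(K)$.
            We put $\alpha^\circ \coloneqq \rho \beta^\circ \colon D \to \Omega^2_\kappa$, so that $\alpha^\circ(u \wedge u') = \rho(u) \wedge \rho(u')$. Note that $\alpha^\circ \neq 0$.
    \end{enumerate}
\end{definition}

\begin{definition}
    Let $\Sigma$ be the set of elements of $D$ of the form $\sum_{i=1}^r u_i \wedge u_i'$ with $u_i,u_i' \in V$.
    It is finite and it spans $D$.
    For a field $F$ of characteristic $p$, we call an additive map $\alpha \colon D \to \Omega^2_F$ \emph{admissible} if its values are logarithmic and $\alpha(\delta)$ has rank at most $2r$ for all $\delta \in \Sigma$.
\end{definition}

\begin{theorem}
    \label{thm:rigid}
    Let $\alpha \colon D \to \Omega^2_{\kappa(\sigma)}$ be admissible. If $\spe_0 \alpha = \alpha^\circ$, then $\alpha = \alpha^\circ$.
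\end{theorem}
\begin{proof}
    Put $F \coloneqq \kappa(\sigma)$ and $\langle u,u' \rangle \coloneqq \alpha(u \wedge u')$.
    Condition (b) of Proposition~\ref{prop:chow} holds for $e_i \coloneqq [x_i]$, since $\spe_0$ maps the product in question to $\rho(x_1) \cdots \rho(x_m) \neq 0$.
    We obtain an additive map $g \colon V \to \Omega^1_F$ and a scalar $c \in F^\times$ with
    \[
        \alpha(u \wedge u') = c\, g(u) \wedge g(u').
    \]
    We abbreviate $g([a])$ to $g(a)$.
    Applying $\spe_0$, we see that $g(u)$ and $g(u')$ are independent whenever $\rho(u)$ and $\rho(u')$ are.
    In particular, $\rho(u) \neq 0$ implies $g(u) \neq 0$.

    Let $a \in S$.
    The forms $\rho(a)$, $\rho(1-a)$ and $\rho(1-a) - \rho(a)$ are non-zero, so the same holds with $g$ in place of $\rho$.
    Moreover, $g(a) \wedge g(1-a) = 0$ by the definition of $D$.
    Hence there is a unique $\varphi(a) \in F \setminus \{0,1\}$ such that
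    \begin{equation}\label{eq:phi}
        g(1-a) = \varphi(a) \bigl( g(1-a) - g(a) \bigr).
    \end{equation}
    For comparison, a direct computation gives
    \begin{equation}\label{eq:phirho}
        \rho(1-a) = \bar a \bigl( \rho(1-a) - \rho(a) \bigr).
    \end{equation}

    \step{Claim 1: $\varphi(ab) = \varphi(a)\varphi(b)$ for every marked pair $(a,b)$.}
    For $z \in S$, write $g(1-z) = t_z\, g(z)$, so that $1/\varphi(z) = 1 - 1/t_z$.
    Put $t \coloneqq t_{ab}$ and $e \coloneqq (1-a)/(1-ab)$. By~\eqref{eq:fiveterm}, we have
    \begin{align*}
        g(e) &= (t_a - t)\, g(a) - t\, g(b), \\
        g(1-e) &= (1-t)\, g(a) + (t_b - t)\, g(b).
    \end{align*}
    These two forms are dependent because $e \in S'$, whereas $g(a)$ and $g(b)$ are independent. Therefore
    \[
        0 = (t_a - t)(t_b - t) + t(1-t) = t_a t_b - t(t_a + t_b - 1).
    \]
    Dividing by $t\,t_a t_b$, we find $1 - 1/t = (1 - 1/t_a)(1 - 1/t_b)$, as claimed.

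    \step{Claim 2: $\varphi(a) \in \kappa$ for all $a \in S$.}
    Let $u \in \{x_i,y_i\}$.
    By Claim~1, we have $\varphi(u^j x_{i+1}) = \varphi(u)^j \varphi(x_{i+1})$ for $0 \leq j \leq n$, and also $\varphi(u^n x_{i+1}) = \varphi(u^n)\varphi(x_{i+1})$.
    Thus $\varphi(u^n) = \varphi(u)^n$.
    It is clear from~\eqref{eq:phi} that $\varphi(a) + \varphi(1-a) = 1$ if both $a$ and $1-a$ lie in $S$.
    Taking $a = x_i^n$, we obtain
    \[
        \varphi(x_i)^n + \varphi(y_i)^n = 1.
    \]
    Since $p \nmid n$ and $n \geq 3$, the Fermat curve of degree $n$ over $\kappa$ is smooth of positive genus.
    By L\"uroth's theorem, its $\kappa(\sigma)$-points are $\kappa$-points.
    So $\varphi(x_i)$ and $\varphi(y_i)$ lie in $\kappa$, and we have just seen that all other values of $\varphi$ are products of these.

    \step{Claim 3: $\varphi(a) = \bar a$ and $g(a) \in F\rho(a)$ for all $a \in S$.}
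    Consider the logarithmic forms $\theta_j \coloneqq \alpha\bigl(([1-a] - [a]) \wedge [x_j]\bigr)$. By~\eqref{eq:phi}, we have
    \begin{equation}\label{eq:theta}
        \alpha([1-a] \wedge [x_j]) = \varphi(a)\, \theta_j .
    \end{equation}
    Choose $j$ such that $\rho(a)$ and $\rho(x_j)$ are independent; then $\spe_0 \theta_j \neq 0$.
    We apply the $\kappa$-linear map $\spe_0$ to~\eqref{eq:theta} and compare with~\eqref{eq:phirho}. This gives $\varphi(a) = \bar a$.

    Now let $j$ be arbitrary.
    By~\eqref{eq:theta}, both $\theta_j$ and $\bar a\theta_j$ are closed, so $d\bar a \wedge \theta_j = 0$.
    As $\theta_j$ is a non-zero scalar times $g(a) \wedge g(x_j)$, the $2$-form $d\bar a \wedge g(a)$ is annihilated by the $m$ independent forms $g(x_j)$.
    It vanishes by Lemma~\ref{lem:ext}(i).

    \step{Claim 4: $\alpha = \alpha^\circ$.}
    For $a \in S$, write $g(a) = \lambda_a \rho(a)$.
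    By~\eqref{eq:phi}, \eqref{eq:phirho} and Claim~3, we also have $g(1-a) = \lambda_a \rho(1-a)$.
    For a marked pair $(a,b)$, the equation $g(ab) = g(a) + g(b)$ forces $\lambda_a = \lambda_b = \lambda_{ab}$.
    The pairs $(x_i,x_{i+1})$ and $(y_i,x_{i+1})$ are marked, and each marked pair has some $x_i$ or $y_i$ as an entry.
    Hence all $\lambda_a$ are equal.
    It follows that $g$ is a scalar multiple of $\rho$ on $V$, so $\alpha = f\alpha^\circ$ for some $f \in F$.

    The forms $f\rho(x_i)\rho(x_j)$ are closed, so $df \wedge \rho(x_i)\rho(x_j) = 0$ for all $i$ and $j$.
    Therefore $df = 0$, and $f = h^p$ for some $h \in F$.
    Since $f\rho(x_1)\rho(x_2)$ is logarithmic, the Cartier operator gives $h = f$.
    Thus $f \in \F_p$, and $\spe_0 \alpha = \alpha^\circ$ shows that $f = 1$.
\end{proof}

\section{Constructing the group}
\label{sec:group}

It remains to find a connected group whose torsors reduce to admissible maps.
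We first explain the construction in general and then verify its hypothesis type by type.

\subsection{The general procedure}

\begin{definition}
    \label{def:width}
    Let $H$ be a connected semisimple group with a central subgroup $\mu \cong \Z/p$ and put $\oH \coloneqq H/\mu$.
    Let $\partial \colon H^1(L,\oH) \to H^2(L,\mu) = k_2(L)$ be the connecting map.
    We say that $(H,\mu)$ has \emph{width} $r \geq 1$ if the following two conditions hold for every finitely generated extension $L$ of $\C$.
    \begin{enumerate}[label={\rm (W\arabic*)}]
        \item Every sum of $r$ symbols lies in the image of $\partial$.
        \item If $L$ is a valued field and $b$ lies in the image of $\partial$, then $\rho(b)$ has rank at most $2r$.
    \end{enumerate}
    Neither condition depends on the choice of the isomorphism $\mu \cong \Z/p$.
\end{definition}

\begin{definition}
    \label{def:G}
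    Let $(H,\mu)$ have width $r$ and let $D$ and $\Sigma$ be as in Section~\ref{sec:rigid}.
    Since $\Sigma$ spans $D$, restriction to $\Sigma$ embeds $C \coloneqq \Hom(D,\mu)$ into the central subgroup $\mu^\Sigma$ of $H^\Sigma$. We define
    \[
        G \coloneqq H^\Sigma / C .
    \]
    This is a connected semisimple group.
    For a $G$-torsor $\xi$ over $L$, we denote its image under the connecting map by
    \[
        \beta_\xi \in H^2(L,C) = \Hom(D,k_2(L)).
    \]
\end{definition}

\begin{lemma}
    \label{lem:torsors}
    A linear map $\beta \colon D \to k_2(L)$ is of the form $\beta_\xi$ if and only if $\beta(\delta)$ lies in the image of $\partial$ for every $\delta \in \Sigma$.
\end{lemma}
\begin{proof}
    A $G$-torsor $\xi$ induces a torsor $(\xi_\delta)_{\delta \in \Sigma}$ under $\oH{}^\Sigma$, and $\beta_\xi(\delta) = \partial\xi_\delta$ by the naturality of connecting maps.
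    Conversely, suppose that $\beta(\delta) = \partial\xi_\delta$ for all $\delta \in \Sigma$, and consider the central extension
    \[
        1 \to \mu^\Sigma/C \to G \to \oH{}^\Sigma \to 1 .
    \]
    The obstruction to lifting $(\xi_\delta)$ to $G$ is the image of $(\partial\xi_\delta) \in H^2(L,\mu^\Sigma)$ in $H^2(L,\mu^\Sigma/C)$.
    It vanishes because $(\partial\xi_\delta)$ comes from $\beta \in H^2(L,C)$.
    For any lift $\xi$, the maps $\beta_\xi$ and $\beta$ agree on $\Sigma$, and hence on $D$.
\end{proof}

\begin{proposition}
    \label{prop:nontrivial}
    Let $G$ be as in Definition~\ref{def:G} and $K$ as in Definition~\ref{def:system}. There is a $G$-torsor over $K$ that is not $R$-trivial.
\end{proposition}
\begin{proof}
    For $\delta \in \Sigma$, the class $\beta^\circ(\delta)$ is a sum of $r$ symbols.
    By (W1) and Lemma~\ref{lem:torsors}, there is a $G$-torsor $\xi$ over $K$ with $\beta_\xi = \beta^\circ$.

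    Suppose that $\xi$ is $R$-trivial.
    Choose a torsor over an open subset of $\PP^1_K$ with fiber $\xi$ at $0$ and trivial fiber at $\infty$, and let $\beta \colon D \to k_2(K(s))$ be the map attached to its generic fiber.
    By Hensel's lemma, a $G$-torsor over $K[\![s]\!]$ is isomorphic to the base change of its special fiber.
    So $\beta$ and $\beta^\circ$ agree over $K(\!(s)\!)$, and $s_0\beta = \beta^\circ$.
    In the same way, $s_\infty\beta = 0$.

    Apply Proposition~\ref{prop:chain} to the finite set $\beta(D)$ and put $\alpha_j \coloneqq \rho_j\beta \colon D \to \Omega^2_{\kappa(\sigma)}$.
    These maps are admissible, by Lemma~\ref{lem:torsors} and (W2), and they satisfy
    \[
        \spe_0 \alpha_1 = \alpha^\circ, \qquad \spe_\infty \alpha_j = \spe_0 \alpha_{j+1}, \qquad \spe_\infty \alpha_\ell = 0 .
    \]
    If $\spe_0\alpha_j = \alpha^\circ$, then $\alpha_j = \alpha^\circ$ by Theorem~\ref{thm:rigid}, and hence $\spe_\infty\alpha_j = \alpha^\circ$.
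    By induction on $j$, we arrive at the contradiction $\alpha^\circ = 0$.
\end{proof}

\subsection{The simple types}

\begin{proposition}
    \label{prop:width}
    For each simply connected group $H$ in the following table, the pair $(H,\mu)$ has width $r$.
    \[\begin{array}{cccc} \toprule
        H & p & \mu & r \\ \midrule
        \SL_d & \text{any prime dividing } d & \mu_p & \operatorname{ord}_p(d) \\
        \Spin_d \ (d \geq 5) & 2 & \ker(\Spin_d \to \SO_d) & \lfloor (d-1)/2 \rfloor \\
        \Sp_{2d} & 2 & Z(H) & \operatorname{ord}_2(2d) \\
        E_6 & 3 & Z(H) & 1 \\
        E_7 & 2 & Z(H) & 1 \\ \bottomrule
    \end{array}\]
\end{proposition}
\begin{proof}
    We use the standard descriptions of torsors under classical groups and of their connecting maps from~\cite[\S\S 29, 31]{KMRT98}.
    In the first three cases, we show that the classes in the image of $\partial$ have index dividing $p^r$. This implies (W2), by Lemma~\ref{lem:rho}(ii).
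    \begin{enumerate}
        \item Let $H = \SL_d$. The class $\partial\xi$ is killed by $p$, and it is the class of the algebra of degree $d$ given by the induced $\PGL_d$-torsor. Its index therefore divides $p^r$.
            The action of $\SL_p^r$ on $(\C^p)^{\otimes r} \otimes \C^{d/p^r}$ induces the product map $\mu_p^r \to \mu$ on centers, and hence a homomorphism $\PGL_p^r \to \oH$.
            The resulting $\oH$-torsors realize the sum of the classes of any $r$ algebras of degree $p$. This proves (W1).
        \item Let $H = \Spin_d$. The $\oH$-torsors are the quadratic forms of dimension $d$ and determinant $1$, and $\partial$ is the Hasse--Witt invariant $w_2$.
            Since $-1$ is a square, this is the class of a simple factor of the even Clifford algebra, which has degree $2^r$.
            If $\psi = \langle c \rangle \perp \psi'$ has determinant $1$, then $\psi' \perp c\langle a,b,ab \rangle$ is Witt equivalent to $\psi \perp c\langle 1,a,b,ab \rangle$.
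            It has dimension $\dim\psi + 2$, determinant $1$ and invariant $w_2(\psi) + \{a,b\}$.
            Starting from $\langle 1 \rangle$ or $\langle 1,1 \rangle$ and repeating this $r$ times, we obtain (W1).
        \item Let $H = \Sp_{2d}$. The $\oH$-torsors are the central simple algebras of degree $2d$ with a symplectic involution, and $\partial$ gives the Brauer class. Its index divides $2^r$.
            The tensor product of $r$ quaternion algebras and a matrix algebra of degree $2d/2^r$ carries a symplectic involution, which proves (W1).
        \item Let $H$ be of type $E_6$ or $E_7$. In Bourbaki's numbering of the simple roots, and with $\zeta$ a primitive cube root of unity, the center is generated by
            \[
                \alpha_1^\vee(\zeta)\,\alpha_3^\vee(\zeta^2)\,\alpha_5^\vee(\zeta)\,\alpha_6^\vee(\zeta^2)
                \quad \text{or} \quad
                \alpha_2^\vee(-1)\,\alpha_5^\vee(-1)\,\alpha_7^\vee(-1),
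            \]
            respectively.
            The diagonal map from $\SL_p$ to the corresponding subgroup $\SL_3^2$ or $\SL_2^3$ thus sends the center of $\SL_p$ onto $\mu$.
            The induced map $\PGL_p \to \oH$ proves (W1).
            Condition (W2) is Proposition~\ref{prop:E}. \qedhere
    \end{enumerate}
\end{proof}

\begin{theorem}
    \label{thm:main}
    Let $H$ be a simply connected simple Chevalley group, not of type $G_2$, $F_4$ or $E_8$.
    Choose $\mu$ as in Proposition~\ref{prop:width} and let $G$ be as in Definition~\ref{def:G}.
    \begin{enumerate}
        \item If $k$ is a field of characteristic $0$ and $W$ is a generically free representation of $G$ over $k$, then $k(W)^G$ is not retract rational over $k$.
        \item For every embedding $G \leq \SL_n$ over $\C$, the variety $\SL_n/G$ is not retract rational.
    \end{enumerate}
\end{theorem}
\begin{proof}
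    Over $\C$, both statements follow from Proposition~\ref{prop:nontrivial} and Lemma~\ref{lem:Rtrivial}.
    The subgroup $C = \Hom(D,\mu_p)$ is defined over $\Q$, so $G$ is a split group over $\Q$ and (i) makes sense for every $k$.
    If $k(W)^G$ were retract rational, then $W$ and the maps witnessing this would be defined over a finitely generated subfield of $k$.
    Embedding this subfield into $\C$ gives a contradiction.
\end{proof}

\begin{remark}
    For $H = \SL_2$, the proof concerns nothing more than finite families of quaternion algebras whose Brauer classes satisfy given linear relations.
    The number $N = |\Sigma|$ of simple factors is very large, and we have made no attempt to lower it.
    The groups of type $G_2$, $F_4$ and $E_8$ are excluded because they have trivial center.
\end{remark}

\section{A Frobenius algebra for \texorpdfstring{$G$}{G}}
\label{sec:algebra}

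We finish by returning to the question from the introduction.
Our conventions for Frobenius algebras are those of~\cite{DMVC21}.

\begin{definition}
    \begin{enumerate}
        \item A \emph{Frobenius algebra} is a finite-dimensional commutative algebra, not necessarily associative, with a non-degenerate symmetric bilinear form such that $(ab,c) = (a,bc)$.
            Isomorphisms are required to preserve both the product and the form.
        \item A \emph{twisted form} over $L$ of a complex Frobenius algebra $A$ is a Frobenius algebra over $L$ that becomes isomorphic to $A$ over an algebraic closure of $L$.
            By Galois descent, twisted forms correspond to $\Aut(A)$-torsors.
        \item A \emph{construction with free parameters} for $A$ consists of a multiplication table and a Gram matrix whose entries are regular functions on an open subset $Y$ of a complex affine space, such that each point of $Y(\C)$ yields a Frobenius algebra isomorphic to $A$.
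            A twisted form over $L$ \emph{occurs} in it if it is isomorphic to the algebra given by some point of $Y(L)$.
    \end{enumerate}
\end{definition}

\begin{lemma}
    \label{lem:algebra}
    Every linear algebraic group $G$ is the automorphism group of a unital Frobenius algebra.
\end{lemma}
\begin{proof}
    By a theorem of Gordeev and Popov~\cite{GP03}, we have $G = \Aut(U)$ for some non-zero finite-dimensional algebra $U$, which need not be commutative.
    Write $U \otimes \C^3 = U_1 \oplus U_2 \oplus U_3$ and give $M \coloneqq (U \otimes \C^3) \oplus (U \otimes \C^3)^*$ the hyperbolic form.
    For a $3 \times 3$ matrix $t$, let $\hat t$ be the self-adjoint operator on $M$ that acts as $1 \otimes t$ on the first summand and as its transpose on the second.
    Choose a basis $t_1,\dots,t_9$ of the space of $3 \times 3$ matrices with sum $1$ and with distinct traces.

    Let $A$ be the orthogonal sum of $M$ and a space with orthonormal basis $e_1,\dots,e_9$.
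    Let $\Theta$ be the symmetric trilinear form on $A$ whose only non-zero components are, up to permutation,
    \[
        \Theta(e_j,e_j,e_j) = 1, \qquad \Theta(e_j,w,w') = (\hat t_j w,w'), \qquad \Theta(u_1,u_2,f) = f(u_1u_2),
    \]
    where $w,w' \in M$, $u_1 \in U_1$, $u_2 \in U_2$ and $f \in U_3^*$.
    The rule $(ab,c) = \Theta(a,b,c)$ makes $A$ a Frobenius algebra on which $G$ acts faithfully.
    The $e_j$ are orthogonal idempotents and their sum is a unit.

    Let $\tau \in \Aut(A)$ and write $\ad_a$ for the multiplication by $a$.
    We have $\tr(\ad_w) = 0$ for $w \in M$, and the numbers $z_j \coloneqq \tr(\ad_{e_j}) = 1 + 2\dim(U)\tr(t_j)$ are distinct.
    The element $z \coloneqq \sum_j z_j e_j$ is characterized by $(z,a) = \tr(\ad_a)$, so it is fixed by $\tau$.
    Each $e_j$ is a polynomial in $z$ and is therefore fixed as well.
    Hence $\tau$ preserves $M$ and commutes with all $\hat t$.
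    The two summands of $M$ are the common kernels of the operators $\hat t\hat t' - \widehat{tt'}$ and of the operators $\hat t\hat t' - \widehat{t't}$, respectively, so $\tau$ preserves both.
    It thus acts as $\tau_0 \otimes 1$ on the first summand, for some $\tau_0 \in \GL(U)$, and contragrediently on the second.
    Since $\tau$ preserves $\Theta$, we conclude that $\tau_0 \in \Aut(U) = G$.
\end{proof}

\begin{theorem}
    \label{thm:algebra}
    Let $G$ be as in Theorem~\ref{thm:main}. There exists a unital Frobenius algebra $A$ with $\Aut(A) = G$.
    Every such algebra has a twisted form over $K$ that does not occur in any construction with free parameters.
\end{theorem}
\begin{proof}
    The algebra exists by Lemma~\ref{lem:algebra}.
    A construction with free parameters is a morphism from $Y$ to the orbit $\GL(A)/G$ of the structure tensors of $A$.
    Pulling back $\GL(A) \to \GL(A)/G$, we obtain a $G$-torsor over $Y$ whose fibers correspond to the twisted forms that occur.
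    These fibers are $R$-trivial by Lemma~\ref{lem:Rtrivial}(i).
    So the twist of $A$ by the torsor from Proposition~\ref{prop:nontrivial} does not occur.
\end{proof}

\begin{remark}
    Let $H$ be simply laced of rank at least $2$.
    As in~\cite[\S 8]{DMVC21}, each root subalgebra $\mathfrak{sl}_2$ of the Lie algebra of $G$ splits $A$ into an even and an odd part, and these splittings make $A$ a decomposition algebra.
    Its Miyamoto involutions are the conjugates of the elements $\alpha^\vee(-1)$, which are non-central in the simple factors of $G$ and therefore generate $G(\C)$.
    So $G(\C)$ is also the Miyamoto group of $A$.
    Whether all twisted forms of the $3876$-dimensional algebra for $E_8$ from~\cite{DMVC21,CG21} occur in a construction with free parameters is not decided by our method.
\end{remark}

\appendix

\section{The rank computation for \texorpdfstring{$E_6$ and $E_7$}{E6 and E7}}
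\label{app:E}

Here we verify (W2) for the exceptional groups.
The classes in the image of $\partial$ can have index larger than $p$, so Lemma~\ref{lem:rho}(ii) is not enough.
Instead, we use the norm residue isomorphism theorem of Rost and Voevodsky~\cite{Voe11}, which identifies Milnor $K$-theory modulo $l$ with $H^*(L,\Z/l)$ for all $l$ and all $L \supseteq \C$.

Let $\oH$ be the adjoint group of type $E_6$ or $E_7$, and let $(p,q)$ be $(3,3)$ or $(2,4)$, respectively.
Let $B$ be the topological classifying space of $\oH(\C)$.

\begin{lemma}
    \label{lem:H4}
    The reduction map $H^4(B,\Z) \to H^4(B,\Z/q)$ is surjective.
\end{lemma}
\begin{proof}
    It suffices to show that $H^5(B,\Z)$ is torsion-free, or equivalently, that $H_4(B,\Z)$ is torsion-free.
    The space $B$ is simply connected with $\pi_2(B) = \Z/p$, $\pi_3(B) = 0$ and $\pi_4(B) = \Z$.
    The Serre sequence of $B \to K(\Z/p,2)$ gives an exact sequence
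    \[
        \pi_4(B) \to H_4(B,\Z) \to H_4(K(\Z/p,2),\Z) \to 0,
    \]
    and the last group is cyclic of order $q$~\cite{EM54}.
    So the image $Z$ of $\pi_4(B)$ is a cyclic subgroup of index $q$.

    Let $Q$ be the Weyl-invariant quadratic form with value $1$ on the coroots.
    It defines a generator of $H^4(B,\Q)$ and hence a homomorphism $y \colon H_4(B,\Z) \to \Q$.
    A cocharacter $\nu$ of $\oH$ gives a map $\C\PP^2 \subset B\C^\times \to B$, and $y$ takes the value $Q(\nu)$ on the image of the fundamental class.
    Since $\pi_3(\oH(\C))$ is generated by the image of a root subgroup $\SL_2(\C)$, the class given by a coroot generates $Z$.
    Thus $y$ maps $Z$ isomorphically onto $\Z$.
    For a minuscule coweight $\nu$, we have $Q(\nu) = 2/3$ in type $E_6$ and $Q(\nu) = 3/4$ in type $E_7$.
    Hence $\Z$ has index at least $q$ in the image of $y$, and it follows that $y$ is injective.
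\end{proof}

\begin{proposition}
    \label{prop:E}
    Let $L$ be a valued field that is finitely generated over $\C$ and let $\xi$ be an $\oH$-torsor over $L$. Then $\rho(\partial\xi)$ has rank at most $2$.
\end{proposition}
\begin{proof}
    For an abelian group $M$, let $h^*(M)$ be the direct limit of the singular cohomology groups $H^*(U(\C),M)$, where $U$ runs over the dense open subsets of a smooth model of $L$.
    By Artin's comparison theorem, $h^*(\Z/l) = H^*(L,\Z/l)$.
    Each $a \in L^\times$ defines a map $U(\C) \to \C^\times$ for small $U$, and thus a class $(a) \in h^1(\Z)$ with $(a)^2 = 0$ that lifts the Kummer class of $a$.
    By the norm residue isomorphism theorem, $h^3(\Z) \to h^3(\Z/l)$ is surjective for all $l$.
    Therefore $h^4(\Z)$ is torsion-free; compare~\cite[\S 3]{CTV12}.

    The torsor $\xi$ extends to some $U$ and gives a map $U(\C) \to B$.
    The class $\partial\xi$ is the pullback of the universal obstruction class in $H^2(B,\Z/p)$.
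    The group $H^4(B,\Q)$ is spanned by the second Chern class of the adjoint representation, and the associated algebraic vector bundle is trivial for small $U$.
    Since $h^4(\Z)$ is torsion-free, the pullback $H^4(B,\Z) \to h^4(\Z)$ is zero.
    By Lemma~\ref{lem:H4}, so is the pullback $H^4(B,\Z/q) \to h^4(\Z/q)$.

    There is a natural operation $\mathcal{P} \colon H^2(-,\Z/p) \to H^4(-,\Z/q)$ that sends the reduction of an integral class $z$ to the reduction of $z^2$.
    It is the cup square for $p = 3$ and the Pontryagin square for $p = 2$.
    By the previous paragraph, $\mathcal{P}(\partial\xi) = 0$.
    Write $\partial\xi = \sum_i b_i$ with symbols $b_i = \{a_i,a_i'\}$ and put $z_i \coloneqq (a_i)(a_i') \in h^2(\Z)$. Then
    \[
        \Bigl( \sum_i z_i \Bigr)^2 = 2 \sum_{i<j} z_i z_j
    \]
    is divisible by $q$ in the torsion-free group $h^4(\Z)$.
    In both cases, it follows that $\sum_{i<j} z_i z_j$ is divisible by $p$.
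    Hence $\sum_{i<j} b_i b_j = 0$ in $H^4(L,\Z/p) = k_4(L)$.
    As each $\rho(b_i)$ is decomposable, applying $\rho$ gives $\gamma_2(\rho(\partial\xi)) = 0$.
\end{proof}

\end{document}
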